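\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{conjecture}{Conjecture}
\newtheorem{question}{Question}
\newtheorem{observation}{Observation}
\newtheorem{fact}{Fact}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\MM}{\mathbb{M}}
\newcommand{\tp}{\mathrm{tp}}
\newcommand{\acl}{\mathrm{acl}}
\newcommand{\pcl}{\mathrm{pcl}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\eq}{\mathrm{eq}}

\title{Theories with a minimal model have infinitely many countable models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove Pillay's conjecture from 1978 that a countable complete theory with an infinite minimal model has infinitely many countable models. In particular, this holds for every theory with an infinite algebraic model. The case of an elementary diagram is due to Tanovi\'c.

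Pillay showed that a minimal prime model contains an infinite definable set of algebraic elements, but only after naming parameters, and naming parameters can turn finitely many countable models into infinitely many. We show that a weaker property does survive: if a small theory has a powerful type, then it has one over every finite set. It follows that the prime model over a powerful type is universal. The rest of the proof is a dimension argument inside a single strong type, for a closure operator that is not known to satisfy exchange.
\end{abstract}

\section{Introduction}

Among the oldest problems of model theory is to explain how a complete theory can have finitely many countable models without being countably categorical. Vaught (\cite{Vaught}) shows that the number of countable models is never two, and presents Ehrenfeucht's example where it is three: a dense linear order with an increasing sequence of constants. Theories with finitely many countable models, but more than one, are now called \textit{Ehrenfeucht theories}. The standard examples all come from dense orders or dense trees, and much of the work on the problem asks how far this density is necessary.

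One line of work excludes Ehrenfeucht theories using independence. Baldwin and Lachlan (\cite{BL}) show that no uncountably categorical theory is Ehrenfeucht, and Lachlan (\cite{Lachlan}) extends this to superstable theories. The same conclusion is proven for one-based stable theories by Pillay (\cite{Pillay89}), for finitely based theories by Hrushovski (\cite{Hrushovski}), and for supersimple theories by Kim (\cite{Kim}). Each of these hypotheses restricts the combinatorics of all of the definable sets.

A second line of work makes no such restriction, and assumes only that the theory has one model which is as economical as possible. A model is \textit{minimal} if it has no proper elementary substructure. The field of algebraic numbers, the integers with successor and the standard model of arithmetic are minimal, while a dense linear order is not. Pillay (\cite{Pillay78}) proposes the following.

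\begin{conjecture}\label{conj}
\emph{(Pillay's conjecture on minimal models)}

A complete theory in a countable language with an infinite minimal model has infinitely many countable models.
\end{conjecture}

Past progress concerns two special cases. A model is \textit{algebraic} if all of its elements are algebraic over $\emptyset$, and every algebraic model is minimal. More special still is the case where every element is named by a constant, so that the theory is an elementary diagram. Pillay shows that an elementary diagram has at least four countable models (\cite{Pillay78}), and extends this to algebraic models whose elements have bounded degree (\cite{Pillay80}). He obtains infinitely many models for the diagram of a structure with no order (\cite{Pillay82}). Tanovi\'c (\cite{Tanovic10}, \cite{Tanovic11}) proves the conjecture for all elementary diagrams. In their recent survey, Pillay and Tanovi\'c list both the general conjecture and its case for algebraic models as open (\cite{PT}, Conjectures 2 and 3).

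We prove the general conjecture.

\begin{theorem}\label{main}
Every complete theory in a countable language with an infinite minimal model has infinitely many countable models, up to isomorphism.
\end{theorem}

Two obstacles separate this statement from the case of diagrams. The first has to do with parameters. Pillay shows that a minimal prime model has an infinite definable subset whose elements are all algebraic over some finite set. It is natural to name this finite set, but Woodrow (\cite{Woodrow}) shows that an Ehrenfeucht theory can acquire infinitely many countable models when a constant is added. So even a proof for algebraic models would not directly give Conjecture \ref{conj}. The second obstacle is that algebraic elements are not constants. Their degrees may be unbounded, and a limit of their types may have continuum many extensions to strong types.

For the first obstacle, we replace finiteness of the number of models with one of its consequences. A type is \textit{powerful} if every model realizing it realizes every type over $\emptyset$. Benda (\cite{Benda}) observes that Ehrenfeucht theories have powerful types. They are also \textit{small}, meaning that they have only countably many types over $\emptyset$. Our main technical result says that these two properties together survive the naming of parameters.

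\begin{theorem}\label{relative}
Let $T$ be a small theory with a powerful type $q$.
\begin{enumerate}
\item[(1)] For every finite set $A$, some extension of $q$ to a complete type over $A$ is powerful in the theory obtained by naming $A$.
\item[(2)] Every countable model of $T$ embeds elementarily into every model realizing $q$.
\end{enumerate}
\end{theorem}

The proof iterates isolation over realizations of $q$, in order to place infinitely many configurations below a single pair of tuples. This way of playing a powerful type against smallness goes back to the arguments for stable theories in \cite{Hrushovski} and \cite{Pillay89}. Those arguments rely on forking independence, which is not available to us. In its place we use an amalgam of two saturated models that is extremal for Cantor--Bendixson rank.

For the second obstacle, we work inside a single strong type. Theorem \ref{relative} will bound the lengths of chains of uniformly definable subsets of Pillay's algebraic set. This forces a definable set contained in one of its nonalgebraic strong types to behave like a finite set, and gives each such set a finite dimension. A universal model that is prime over a finite tuple then contains enough of these sets to produce continuum many types.

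In Section \ref{prelim}, we recall the facts of Benda and Pillay from which the proof starts (Facts \ref{benda} and \ref{pillay}). In Section \ref{sec relative}, we prove Theorem \ref{relative}, and deduce a gap in the heights of intervals in definable partial orders (Proposition \ref{gap}). In Section \ref{sec dimension}, we give the dimension argument and complete the proof of Theorem \ref{main}. In Section \ref{sec dense}, we record what our results say about arbitrary Ehrenfeucht theories (Corollary \ref{ehr}) and ask whether minimality can be weakened (Question \ref{question}).

\section{Preliminaries}\label{prelim}

Throughout, $T$ is a complete theory with infinite models in a countable language, and $\MM$ is a monster model of $T$. Tuples are finite, and parameter sets are small subsets of $\MM$ or $\MM^{\eq}$. We write $a \equiv_A b$ for $\tp(a/A) = \tp(b/A)$, and $T_A$ for the theory obtained by naming $A$. A \textit{strong type} is a complete type over $\acl^{\eq}(\emptyset)$. Any two strong types extending the same type over $\emptyset$ are conjugate. For a formula $\psi(x,y)$, the codes (canonical parameters) of the sets $\psi(\MM,c)$ form a sort of $T^{\eq}$, which is definably partially ordered by inclusion.

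\textbf{Small theories and powerful types:} We use the following standard facts from \cite{Vaught}. Smallness passes to $T^{\eq}$, and to $T_A$ for finite $A$. A small theory has a countable saturated model, and a prime model over each finite set $A$. This prime model is atomic over every finite subset containing $A$. In a countable model which is saturated or atomic, tuples with the same type over a finite subset are conjugate by an automorphism of the model fixing that subset.

We allow powerful types to be isolated, so that countably categorical theories need no separate treatment.

\begin{fact}[Benda, \cite{Benda}]\label{benda}
If $T$ has finitely many countable models, then $T$ is small and has a powerful type.
\end{fact}

\begin{proof}
Each countable model realizes countably many types, so $T$ is small. For each of the finitely many countable models that omit some type, choose a realization in $\MM$ of a type that it omits. Let $q$ be the type of the concatenation of these tuples. A countable model realizing $q$ omits no type, so $q$ is powerful by the L\"owenheim--Skolem theorem.
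\end{proof}

We will also need a form of the familiar fact that a small theory has no dense chain of sets definable over a finite set. By a \textit{$\mathbb{Q}$-chain} in a partial order, we mean a strictly increasing sequence $(z_t)_{t \in \mathbb{Q}}$.

\begin{observation}\label{dense chain}
Let $T$ be small, let $A$ be finite, and let $<$ be an $A$-definable partial order in $T^{\eq}$. There is no $\mathbb{Q}$-chain $(z_t)$ such that, for every $t$, the type $\tp(z_t/A)$ is isolated and its realizations form an antichain.
\end{observation}

\begin{proof}
Given such a chain, let $U_t$ be the $A$-definable set of all $x$ with $z \leq x$ for some $z \equiv_A z_t$. If $s<t$, then every conjugate of $z_t$ lies above a conjugate of $z_s$, so $U_t \subseteq U_s$. Moreover $z_s \in U_s \setminus U_t$, since otherwise $z \leq z_s < z_t$ for some $z \equiv_A z_t$. The irrational cuts in this chain of sets give continuum many types over $A$.
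\end{proof}

\textbf{Minimal models:} A minimal model of a small theory is prime, since the prime model embeds into it. It remains minimal when finitely many of its elements are named. We will use minimality twice, both times in the following form.

\begin{observation}\label{build}
Let $M$ be a minimal model, and let $\mathcal{P}$ be a family of finite subsets of $M$ with $\emptyset \in \mathcal{P}$. Suppose that for each $A \in \mathcal{P}$ and each consistent formula $\theta(y)$ over $A$ in one variable, there is $b \in \theta(M)$ with $Ab \in \mathcal{P}$. Then every finite subset of $M$ is contained in a member of $\mathcal{P}$.
\end{observation}

\begin{proof}
By bookkeeping, construct an increasing sequence in $\mathcal{P}$ whose union satisfies the Tarski--Vaught test. The union must be $M$.
\end{proof}

The first application is Pillay's reduction, whose proof we include.

\begin{fact}[Pillay, \cite{Pillay78}]\label{pillay}
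Let $M$ be a minimal model of a small theory. There are a finite $A \subseteq M$ and an infinite $A$-definable set $D$ such that $D(M) \subseteq \acl(A)$.
\end{fact}

\begin{proof}
If $M = \acl(\emptyset)$, take $D$ to be the whole universe. Otherwise fix $a \in M \setminus \acl(\emptyset)$. The family of finite $B \subseteq M$ with $a \notin \acl(B)$ fails the conclusion of Observation \ref{build}. So there are such a $B$ and a consistent formula $\theta(y)$ over $B$ with $a \in \acl(Bb)$ for every $b \in \theta(M)$. Let $D$ be the set of realizations of the isolated, nonalgebraic type $\tp(a/B)$. By homogeneity, every $a' \in D(M)$ also lies in $\acl(Bb)$ for every $b \in \theta(M)$. Take $A = Bb$ for any such $b$.
\end{proof}

\section{A relative Benda theorem}\label{sec relative}

This section and the next are devoted to the following statement, which implies Theorem \ref{main} by Fact \ref{benda}.

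\begin{theorem}\label{main restated}
A small theory with an infinite minimal model has no powerful type.
\end{theorem}

In this section we prove Theorem \ref{relative}, which will let us name the parameters in Fact \ref{pillay}. Minimality plays no part here. Until the end of the section, $T$ is small and $q(x)$ is a powerful type.

For each tuple $c$ there is $a \models q$ with $\tp(c/a)$ isolated, because the prime model over a realization of $q$ realizes $\tp(c)$. So each single type over a finite set $A$ is forced to be realized by some realization of $q$. The difficulty is to force all of them at once. We cannot simply take a limit, since the isolating formulas change as more types are taken into account. We need to be able to merge two realizations of $q$ into one, using a formula that does not depend on the pair.

\begin{definition}
A formula $\theta(x,y)$ over $\emptyset$ is \textit{$q$-preserving} if $q(x) \cup \{\theta(x,y)\} \vdash q(y)$. For such a formula, $a$ is a \textit{$\theta$-ancestor} of $b$ if $a \models q$ and $\models \theta(a,b)$. It is an \textit{ancestor} of $b$ if it is a $\theta$-ancestor for some $q$-preserving $\theta$. A pair $(a_1,a_2)$ is \textit{linked} if $a_1$ and $a_2$ are ancestors of a common tuple.
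\end{definition}

The ancestor relation is the usual relation of semi-isolation on the realizations of $q$ (see \cite{Pillay83}). The $q$-preserving formulas include $x=y$, and are closed under finite disjunction and under composition,
\[ (\theta \circ \theta')(x,y) := \exists z\, (\theta(x,z) \wedge \theta'(z,y)). \]
So the ancestor relation is reflexive and transitive. We write $\theta^n$ for the $n$-fold composition. Any two realizations of $q$ have a common ancestor, since their joint type is isolated over some realization of $q$. Whether a pair is linked, and whether it has a common $\theta$-ancestor, depend only on its type.

Let $R$ be the space of complete types over $\emptyset$ extending $q(x) \cup q(y)$. It is countable and compact, so each of its points has an ordinal Cantor--Bendixson rank, which we just call its rank. Our first lemma places any two linked pairs side by side, in a position where they can be merged using a fixed formula.

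\begin{lemma}\label{square}
There is a $q$-preserving formula $\psi$ with the following property. If $(a_1,a_2)$ and $(b_1,b_2)$ are linked pairs, then there is $(b_1',b_2') \equiv (b_1,b_2)$ such that, for $i=1,2$, the tuples $a_i$ and $b_i'$ have a common $\psi$-ancestor.
\end{lemma}

\begin{proof}
Let $S$ be the countable saturated model. Let $\mathcal{X}$ be the compact space of all types
\[ \eta = \tp\big((f(m))_{m \in S},\ (g(m))_{m \in S}\big), \]
where $f,g : S \to \MM$ are elementary embeddings. For realizations $a,b$ of $q$ in $S$, put $\eta[a,b] := \tp(f(a),g(b))$. The map $\eta \mapsto \eta[a,b]$ from $\mathcal{X}$ to $R$ is continuous.

For an ordinal $\alpha$, let $\mathcal{X}_\alpha(a,b)$ be the set of $\eta \in \mathcal{X}$ such that $\eta[a',b']$ has rank at least $\alpha$ whenever $a',b'$ are tuples in $S$, $a'$ is an ancestor of $a$, and $b'$ is an ancestor of $b$. These sets are closed and decrease with $\alpha$. We have $\mathcal{X}_0(a,b) = \mathcal{X}$, the set at a limit ordinal is the intersection of the earlier ones, and the sets are eventually empty. By compactness, there is a largest $\alpha$ with $\mathcal{X}_\alpha(a,b) \neq \emptyset$. The group $\Aut(S) \times \Aut(S)$ acts on $\mathcal{X}$ and is transitive on the pairs $(a,b)$, so $\alpha$ does not depend on $(a,b)$. Fix this $\alpha$.

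We claim that there is a $q$-preserving $\psi$ such that, for all $a,b \models q$ in $S$:

\medskip
($*$) if $\eta \in \mathcal{X}_\alpha(a,b)$, then every pair realizing $\eta[a,b]$ has a common $\psi$-ancestor.
\medskip

By the same transitivity, it suffices to find $\psi$ for one pair $(a,b)$. Let $\eta \in \mathcal{X}_\alpha(a,b)$. Since $\mathcal{X}_{\alpha+1}(a,b)$ is empty, there are ancestors $a',b'$ of $a,b$ in $S$ for which $\eta[a',b']$ has rank exactly $\alpha$. This type is isolated among the types of rank at least $\alpha$, and $\eta'[a',b']$ has rank at least $\alpha$ for every $\eta' \in \mathcal{X}_\alpha(a,b)$. Hence
\[ \{\eta' \in \mathcal{X}_\alpha(a,b) : \eta'[a',b'] = \eta[a',b']\} \]
is a relatively open neighborhood of $\eta$. By compactness, there are finitely many triples $(a^k,b^k,t^k)$, with $a^k,b^k$ ancestors of $a,b$ in $S$ and $t^k \in R$, such that each $\eta \in \mathcal{X}_\alpha(a,b)$ has $\eta[a^k,b^k] = t^k$ for some $k$.

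Taking a finite disjunction, choose a $q$-preserving $\theta$ such that, for every $k$, the tuple $a^k$ is a $\theta$-ancestor of $a$, the tuple $b^k$ is a $\theta$-ancestor of $b$, and pairs of type $t^k$ have a common $\theta$-ancestor. If $(f,g)$ realizes $\eta \in \mathcal{X}_\alpha(a,b)$ and $\eta[a^k,b^k] = t^k$, then a common $\theta$-ancestor of $f(a^k)$ and $g(b^k)$ is a common $\theta^2$-ancestor of $f(a)$ and $g(b)$. So $\psi := \theta^2$ satisfies ($*$).

Now let $a_1,a_2$ be ancestors of $a$, and let $b_1,b_2$ be ancestors of $b$. Conjugating the two triples separately, we may assume that both lie in $S$. Choose $\eta \in \mathcal{X}_\alpha(a,b)$, realized by $(f,g)$. By transitivity of the ancestor relation, $\mathcal{X}_\alpha(a,b) \subseteq \mathcal{X}_\alpha(a_i,b_i)$ for $i=1,2$. So by ($*$), $f(a_i)$ and $g(b_i)$ have a common $\psi$-ancestor. Apply an automorphism of $\MM$ taking $f(a_1a_2)$ to $a_1a_2$.
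\end{proof}

Iterating this lemma, we can put any sequence of linked pairs below one pair, at depths that do not depend on the sequence. Smallness then allows a diagonal argument.

\begin{lemma}\label{uniform}
There is a $q$-preserving formula $\chi$ such that every linked pair has a common $\chi$-ancestor.
\end{lemma}

\begin{proof}
Let $\psi$ be as in Lemma \ref{square}. For $i \geq 1$, say that a pair $(z,z')$ of realizations of $q$ \textit{covers $r \in R$ at depth $i$} if there is $(y,y') \models r$ with $\models \psi^i(z,y) \wedge \psi^i(z',y')$. This depends only on $\tp(z,z')$.

We first show that for any types $r_1,\ldots,r_n$ of linked pairs, some linked pair covers each $r_i$ at depth $i$. For $n=0$, any linked pair will do. For $n>0$, induction gives a linked pair $(u,u')$ that covers $r_i$ at depth $i-1$ for $2 \leq i \leq n$. By Lemma \ref{square}, there are $(y,y') \models r_1$, a common $\psi$-ancestor $z$ of $u$ and $y$, and a common $\psi$-ancestor $z'$ of $u'$ and $y'$. The pair $(z,z')$ is linked because $(u,u')$ is, and it covers each $r_i$ at depth $i$. By compactness, for any infinite sequence $r_1,r_2,\ldots$ of types of linked pairs, some pair of realizations of $q$ covers each $r_i$ at depth $i$.

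Enumerate $R$ as $s_1,s_2,\ldots$, allowing repetitions. Suppose that for every $i$ there is a type $r_i$ of a linked pair that pairs of type $s_i$ do not cover at depth $i$. Then the pair just obtained for the sequence $(r_i)$ has none of the types $s_i$, which is absurd. So for some $i$, pairs of type $s_i$ cover the type of every linked pair at depth $i$. Choose a $q$-preserving $\theta$ such that pairs of type $s_i$ have a common $\theta$-ancestor, and put $\chi := \theta \circ \psi^i$.
\end{proof}

The restriction to linked pairs costs us nothing, since we can arrange for all the tuples we wish to merge to be ancestors of one fixed tuple. We now prove Theorem \ref{relative}.

\begin{proof}
(1) Regard $A$ as a tuple, and fix $b \models q$. Let $c_1,c_2,\ldots$ be tuples realizing all the complete types over $A$ in finitely many variables. For each $j$, choose $a_j \models q$ and a formula $\theta_j(a_j;u,v,y)$ isolating $\tp(A,c_j,b/a_j)$. In particular, each $a_j$ is an ancestor of $b$.

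Let $\chi$ be as in Lemma \ref{uniform}. We claim that there is $w \models q$ with $\models \chi^j(w,a_j)$ for all $j \geq 1$. Given $n$, put $w_n := a_n$, and for $j = n-1,\ldots,1$ let $w_j$ be a common $\chi$-ancestor of $a_j$ and $w_{j+1}$. This is possible because $a_j$ and $w_{j+1}$ are both ancestors of $b$. Then $\models \chi^j(w_1,a_j)$ for all $j<n$, and the claim follows by compactness.

The tuple $c_j$ satisfies the following formula in $v$ over $Aw$:
\[ \exists x\, \exists y\, \big(\chi^j(w,x) \wedge \theta_j(x;A,v,y)\big). \]
For any solution $c$ of this formula, the witness $x$ realizes $q$, so $Ac \equiv Ac_j$. Thus every model containing $Aw$ realizes every $\tp(c_j/A)$. That is, $\tp(w/A)$ is powerful in $T_A$.

(2) Let $N$ realize $q$. Call a finite $A \subseteq N$ \textit{good} if $N$ realizes all complete types over $A$ in finitely many variables. The empty set is good. Suppose $A$ is good and $c$ is any element of $\MM$. By (1), choose $w$ with $\tp(w/Ac)$ powerful in $T_{Ac}$, and realize $\tp(cw/A)$ by $c'w'$ in $N$. Then $Ac'$ is good. So an elementary map from a finite subset of a model of $T$ onto a good subset of $N$ extends to any further element, again with good image. Applying this along an enumeration of a countable model gives the embedding.
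\end{proof}

Universality lets us move a dense chain into a model that is atomic over a finite set, where Observation \ref{dense chain} applies. In a partial order, define the \textit{height} of an open interval $(a,b)$ to be the supremum of the sizes of its finite chains.

\begin{proposition}\label{gap}
Let $T$ be small with a powerful type, and let $<$ be a $\emptyset$-definable partial order in $T^{\eq}$. There is an integer $h \geq 1$ such that every interval of height at least $h$ has infinite height.

If $<$ has arbitrarily long finite chains, then it contains a nonempty $\emptyset$-definable dense strict partial order, and so has a $\mathbb{Q}$-chain in every model of $T^{\eq}$.
\end{proposition}

\begin{proof}
Suppose that for every $n$ there is an interval $(a_n,b_n)$ of finite height at least $n$. Let $\tp(a,b)$ be an accumulation point of the types $\tp(a_n,b_n)$. Then $(a,b)$ has infinite height, so it contains a $\mathbb{Q}$-chain. Moreover, every nonempty subset of $(a,b)$ definable with parameters has a minimal element. Indeed, for each defining formula this is a first-order property of the endpoints, and it holds of every $(a_n,b_n)$.

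Let $A \subseteq \MM$ be a finite set over which $a$ and $b$ are definable. By Theorem \ref{relative}(1), choose $w$ with $\tp(w/A)$ powerful in $T_A$, and let $N$ be prime over $Aw$. By Theorem \ref{relative}(2) applied to $T_A$, the interval $(a,b)$ has a $\mathbb{Q}$-chain $(z_t)$ in $N^{\eq}$. Each $\tp(z_t/Aw)$ is isolated, so its realizations form a definable subset of $(a,b)$. This set has a minimal element, and all of its elements are conjugate, so it is an antichain. This contradicts Observation \ref{dense chain}.

For the second statement, write $a \ll b$ if $(a,b)$ has height at least $h$. This is a nonempty $\emptyset$-definable strict partial order contained in $<$. If $a \ll b$, then $(a,b)$ contains a chain of size $2h+1$, whose middle element $c$ satisfies $a \ll c \ll b$. Density is first-order, so repeated bisection gives a $\mathbb{Q}$-chain in any model.
\end{proof}

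\section{A dimension argument without exchange}\label{sec dimension}

Suppose, toward a contradiction to Theorem \ref{main restated}, that $T$ is small, has a powerful type, and has a minimal model $M$. Name the finite set given by Fact \ref{pillay}. By Theorem \ref{relative}(1), all three assumptions still hold. So we may assume that there is an infinite $\emptyset$-definable set $D$ with
\[ C := D(M) = D \cap \acl(\emptyset). \]
Every isolated type in $D$ is realized in $M$, and so is algebraic. The space of types in $D$ is infinite, countable and compact, so it has a point $p$ of Cantor--Bendixson rank $1$. Shrinking $D$, we may assume that $p$ is the only nonalgebraic type in $D$. We keep these assumptions for the whole section.

We start with the second use of minimality, which shows that parameters from $M$ give essentially no new subsets of $D$. The Baire category step in the proof is the usual way of finding open orbits in Newelski's theory of small profinite structures (\cite{Newelski}).

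\begin{lemma}\label{codes}
The code of every $M$-definable subset of $D$ belongs to $\acl^{\eq}(\emptyset)$.
\end{lemma}

\begin{proof}
Let the set be $\psi(\MM,c)$, with $c$ in $M$. For finite $A \subseteq M$, put
\[ O(A) := \{\psi(C,c') : c' \equiv_A c\} \subseteq 2^C, \]
where $c'$ ranges over $\MM$ and $2^C$ has the product topology. The group $\Aut(\MM/A)$ acts on $2^C$ by homeomorphisms, and $O(A)$ is the orbit of $\psi(C,c)$. It is compact, being a continuous image of a closed set of types over $A \cup C$.

Suppose $O(A)$ is infinite, and let $\theta(y)$ be a consistent formula over $A$. We find $b \in \theta(M)$ with $O(Ab)$ infinite. Fix $b_0 \in \theta(M)$. By smallness, $O(A)$ is a countable union of orbits of $\Aut(\MM/Ab_0)$, each of which is again compact. By the Baire category theorem, one of these orbits $O'$ has nonempty interior in $O(A)$. The space $O(A)$ is infinite, compact and homogeneous, so it has no isolated points. Hence $O'$ is infinite.

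A basic open condition on $\psi(C,c')$ is expressed by a formula in $c'$ over $C \subseteq M$, and $\tp(c/A)$ is isolated. So there is $c'$ in $M$ with $c' \equiv_A c$ and $\psi(C,c') \in O'$. Choose $\sigma \in \Aut(M/A)$ with $\sigma(c') = c$, and put $b := \sigma(b_0)$. Then $O(Ab) = \sigma(O')$ is infinite.

On the other hand, $O(A)$ is a singleton when $A$ contains $c$. By Observation \ref{build}, $O(\emptyset)$ must be finite. An $M$-definable subset of $D$ is determined by its intersection with $C$, so the code of $\psi(\MM,c)$ has a finite orbit under $\Aut(M)$. Its type is therefore isolated with finitely many realizations in $M^{\eq}$, and so is algebraic.
\end{proof}

Together with the previous section, this rules out the strict order property for subsets of $D$.

\begin{lemma}\label{chains}
Let $\psi(x,y)$ be a formula implying $x \in D$. There is a finite bound on the lengths of strictly increasing chains of sets of the form $\psi(\MM,c)$.
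\end{lemma}

\begin{proof}
Otherwise Proposition \ref{gap}, applied to inclusion, gives a $\mathbb{Q}$-chain of codes of such sets in $M^{\eq}$. By Lemma \ref{codes}, each code has an algebraic type, which is in particular isolated. A finite set of conjugates has a minimal element, and so is an antichain. This contradicts Observation \ref{dense chain}.
\end{proof}

We now define our closure operator. It is a variant of the semi-isolation closure that is used for diagrams in \cite{Pillay82} and \cite{Tanovic11}.

\begin{definition}
A formula $\delta(x,y)$ of $T^{\eq}$ without parameters is \textit{finitary} if $\delta(x,c)$ has finitely many solutions for every $c$ in $M^{\eq}$. For $A \subseteq \MM^{\eq}$, the \textit{pseudo-algebraic closure} $\pcl(A)$ is the union of the sets $\delta(\MM^{\eq},a)$, for $\delta$ finitary and $a$ a tuple from $A$.

A linearly ordered sequence $(b_i)$ is \textit{independent over $A$} if $b_i \notin \pcl(A \cup \{b_j : j<i\})$ for every $i$. When $A = \emptyset$, we just call it independent.
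\end{definition}

No uniform bound on the number of solutions is required, so $\delta(x,a)$ may have infinitely many solutions when $a$ lies outside $M^{\eq}$. We do not claim that $\pcl$ satisfies exchange, and so the order of an independent sequence matters. The following properties will be enough.

\begin{lemma}\label{closure}
\leavevmode
\begin{enumerate}
\item[(1)] The operator $\pcl$ is automorphism-invariant and has finite character. We have $A \subseteq \pcl(A)$, and $B \subseteq \pcl(A)$ implies $\pcl(B) \subseteq \pcl(A)$. Also $\pcl(M^{\eq}) = M^{\eq}$.
\item[(2)] If $X \subseteq \pcl(A)$ is definable with any parameters and has code $e$, then $e \in \pcl(A)$ and $X \subseteq \pcl(e)$.
\item[(3)] If $\bar b$ is a finite sequence independent over $A$, and $B \supseteq A$, then some $\bar b' \equiv_A \bar b$ is independent over $B$. Consequently, for any tuple $c$ there is $c' \equiv_A c$ with $\bar b$ independent over $Ac'$.
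\end{enumerate}
\end{lemma}

\begin{proof}
(1) The formula $x=y$ is finitary. If $\delta(x,y,z_1,\ldots,z_n)$ is finitary in $x$ and each $\delta_i(z_i,y)$ is finitary in $z_i$, then $\exists \bar z\, (\delta(x,y,\bar z) \wedge \bigwedge_i \delta_i(z_i,y))$ is finitary in $x$. The rest is immediate from the definition.

For the other parts, note that finite disjunctions of finitary formulas are finitary, and that
\begin{equation}\label{trick}
\text{if } \theta(x,a) \vdash \delta(x,d) \text{ with } \delta \text{ finitary, then } \theta(\MM^{\eq},a) \subseteq \pcl(a).
\end{equation}
This holds because $\theta(x,y) \wedge \exists z\, \forall x'\, (\theta(x',y) \to \delta(x',z))$ is finitary: for $y$ in $M^{\eq}$, a witness $z$ can be found in $M^{\eq}$ if there is one at all.

(2) By compactness, $X \subseteq \delta(\MM^{\eq},a)$ for some finitary $\delta$ and some $a$ from $A$. So $X \subseteq \pcl(e)$ by (\ref{trick}). For $u$ in the sort of $e$, consider the formula saying that the set coded by $u$ is contained in $\delta(\MM^{\eq},y)$. It is finitary in $u$, since a finite set has finitely many subsets. So $e \in \pcl(A)$.

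(3) Let $b \notin \pcl(A)$. If every realization of $\tp(b/A)$ were in $\pcl(B)$, then by compactness some formula of $\tp(b/A)$ would imply an instance of a finitary formula, contradicting (\ref{trick}). This proves the first statement for one element. The general case follows by moving the terms of $\bar b$ one at a time, each over $A$ and the preceding terms. For the second statement, take $B = Ac$ and apply an automorphism over $A$ sending $\bar b'$ to $\bar b$.
\end{proof}

The next lemma is our reason for working inside one strong type. A formula implying $p$ need only avoid the algebraic points of $D$, but a formula implying a strong type fits, up to conjugation, inside every infinite $M$-definable subset of $D$.

\begin{lemma}\label{strong type}
Let $s$ be a strong type extending $p$. If $\psi(x,c) \vdash s(x)$, then $\psi(\MM,c) \subseteq \pcl(c)$.
\end{lemma}

\begin{proof}
We may assume that $\psi(x,y)$ implies $x \in D$. Suppose the conclusion fails. Then for every $\theta(y) \in \tp(c)$, the formula $\theta(y) \wedge \psi(x,y)$ is not finitary, so there is $c' \in \theta(M)$ with $\psi(\MM,c')$ infinite. We show that every infinite set $\psi(\MM,c')$ with $c'$ in $M$ properly contains another, which contradicts Lemma \ref{chains}.

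Let $Y$ be obtained from $\psi(\MM,c')$ by removing one of its points in $M$. By Lemma \ref{codes}, $Y$ is definable over $\acl^{\eq}(\emptyset)$. Being infinite, $Y$ contains a nonalgebraic element of $D$, which must realize $p$. It therefore contains all realizations of the strong type of that element. This strong type is conjugate to $s$, so $\psi(\MM,c)$ is contained in one of the finitely many conjugates of $Y$.

The last statement is expressed by a formula $\theta(y) \in \tp(c)$. So there is $c''$ in $M$ such that $\psi(\MM,c'')$ is infinite and contained in a conjugate $Y'$ of $Y$. The codes of $Y$ and $Y'$ lie in $M^{\eq}$ and have the same type, so some $\sigma \in \Aut(M)$ takes the code of $Y'$ to the code of $Y$. Then $\psi(\MM,\sigma(c''))$ is an infinite subset of $Y$, as required.
\end{proof}

For a definable set $F$, let $\dim(F/A)$ be the supremum of the lengths of the finite sequences in $F$ that are independent over $A$. By Lemma \ref{closure}(1), $A \subseteq \pcl(B)$ implies $\dim(F/B) \leq \dim(F/A)$. A second application of the bound on chains makes this dimension finite for the sets we need.

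\begin{lemma}\label{finite dimension}
Let $F = \delta(\MM,c)$, where $\delta(x,y)$ is finitary and implies $x \in D$. Then $\dim(F/A)$ is finite for every $A$. If $A \subseteq B$ and some element of $F$ lies in $\pcl(B) \setminus \pcl(A)$, then $\dim(F/B) < \dim(F/A)$.
\end{lemma}

\begin{proof}
For the first statement we may take $A = \emptyset$. Let $b_1,\ldots,b_n \in F$ be independent. We choose $c_1,\ldots,c_n$ so that, with $E_0 := \emptyset$ and $E_j := F \cap \delta(\MM,c_j)$,
\begin{itemize}
\item $E_{j-1} \cup \{b_j\} \subseteq E_j$, and
\item $b_{j+1},\ldots,b_n$ is independent over $c_1 \ldots c_j$.
\end{itemize}
Suppose $c_1,\ldots,c_{j-1}$ have been chosen. Let $e$ be the code of $E_{j-1}$, omitting $e$ if $j=1$. By Lemma \ref{closure}(2), $e \in \pcl(c_{j-1})$. So $b_{j+1},\ldots,b_n$ is independent over $H := c_1 \ldots c_{j-1}\, e\, b_j$. By Lemma \ref{closure}(3), there is $c_j \equiv_H c$ such that $b_{j+1},\ldots,b_n$ is independent over $Hc_j$. The inclusion $E_{j-1} \cup \{b_j\} \subseteq \delta(\MM,c)$ is part of $\tp(c/H)$, so it also holds for $c_j$. This completes the construction.

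For $j<n$, we have $b_{j+1} \in E_{j+1} \setminus E_j$, because $E_j \subseteq \pcl(c_j)$. So the $E_j$ form a strictly increasing chain of instances of $\delta(x,y) \wedge \delta(x,y')$, and Lemma \ref{chains} bounds $n$.

For the second statement, let $b \in F$ lie in $\pcl(B) \setminus \pcl(A)$. Putting $b$ in front of a sequence in $F$ independent over $B$ gives a longer sequence in $F$ independent over $A$.
\end{proof}

We can now show that the closure of a finite tuple contains no densely ordered independent sequence. Each cut in such a sequence determines a list of dimensions, and we will record this list in the type of two copies of the tuple. For ordinary algebraic closure, one would use Neumann's separation lemma (\cite{Neumann}) to make the closures of the two copies meet exactly in the closure of the cut. Here we can only do this for finitely many formulas at a time, but the dimensions will survive passage to the limit.

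\begin{lemma}\label{continuum}
For no finite tuple $w$ does $D \cap \pcl(w)$ contain an independent sequence $(x_t)_{t \in \mathbb{Q}}$.
\end{lemma}

\begin{proof}
Suppose it does. Choose finitary formulas $\delta_1(x,y),\delta_2(x,y),\ldots$, each implying the next and implying $x \in D$, such that the sets $F_j := \delta_j(\MM,w)$ together contain all the $x_t$. For a tuple $v$ of the same length as $w$, let $e_j(v)$ be the code of
\[ \delta_j(\MM,w) \cap \delta_j(\MM,v), \]
and let $E(v) := \{e_j(v) : j \geq 1\}$. Each $e_j(v)$ is a $\emptyset$-definable function of $(w,v)$. So the sequence of integers $(\dim(F_j/E(v)))_{j \geq 1}$ depends only on $\tp(w,v)$.

For a real number $r$, let $A_r := \{x_t : t<r\}$. We claim that there is $v$ with
\begin{equation}\label{record}
\dim(F_j/E(v)) = \dim(F_j/A_r) \quad \text{for all } j.
\end{equation}
For each $j$, fix a sequence $\bar b_j$ in $F_j$ of length $\dim(F_j/A_r)$ that is independent over $A_r$. Consider the following conditions on $v$:
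\begin{itemize}
\item $v \equiv_{A_r} w$, and
\item for all $j$ and $n$, the sequence $\bar b_j$ is independent over $A_r \cup \{e_1(v),\ldots,e_n(v)\}$.
\end{itemize}
These conditions form a partial type in $v$, because independence is expressed by negations of finitary formulas.

To see that this partial type is consistent, fix $n$. By Lemma \ref{closure}(3), choose $v \equiv_{A_r} w$ with $\bar b_n$ independent over $A_r v$. Then $\dim(F_n/A_r v) = \dim(F_n/A_r)$, so Lemma \ref{finite dimension} gives
\[ F_n \cap \pcl(A_r v) \subseteq \pcl(A_r). \]
In particular, for $i \leq n$ the set coded by $e_i(v)$ is contained in $\pcl(A_r)$. By Lemma \ref{closure}(2), $e_1(v),\ldots,e_n(v) \in \pcl(A_r)$. So every $\bar b_j$ remains independent over $A_r \cup \{e_1(v),\ldots,e_n(v)\}$. Consistency follows by compactness.

Let $v$ satisfy all of the conditions. The sequences $\bar b_j$ show that $\dim(F_j/E(v)) \geq \dim(F_j/A_r)$. Conversely, each $x_t \in A_r$ lies in some $F_i$, and then also in $\delta_i(\MM,v)$, since $v \equiv_{A_r} w$. So $x_t$ lies in the set coded by $e_i(v)$, and $x_t \in \pcl(e_i(v))$ by Lemma \ref{closure}(2). Thus $A_r \subseteq \pcl(E(v))$, which gives the reverse inequality and proves (\ref{record}).

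Finally, let $r<r'$. Choose a rational $t$ with $r<t<r'$, and $j$ with $x_t \in F_j$. Then $x_t \in A_{r'} \setminus \pcl(A_r)$, so $\dim(F_j/A_{r'}) < \dim(F_j/A_r)$ by Lemma \ref{finite dimension}. By (\ref{record}), distinct real numbers give distinct types $\tp(w,v)$. This contradicts smallness.
\end{proof}

We can now finish the proof of Theorem \ref{main restated}, and with it the proof of Theorem \ref{main}.

\begin{proof}
Let $s$ be a strong type extending $p$. Since $M$ omits $p$ and $\pcl(M^{\eq}) = M^{\eq}$, no realization of $s$ lies in $\pcl(\acl^{\eq}(\emptyset))$. Applying Lemma \ref{closure}(3) repeatedly over $\acl^{\eq}(\emptyset)$, we find arbitrarily long finite independent sequences of realizations of $s$. By compactness, there is an independent sequence $(x_t)_{t \in \mathbb{Q}}$ of realizations of $s$.

Let $N$ be prime over a realization $w_0$ of a powerful type. By Theorem \ref{relative}(2), a countable model containing the $x_t$ embeds elementarily into $N$. So after applying an automorphism, and replacing $s$ by its image, we may assume that all the $x_t$ lie in $N$.

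Put $w := w_0x_0$. Then $N$ is atomic over $w$, so each $\tp(x_t/w)$ is isolated by a formula $\psi_t(x,w)$. Having the same strong type as $x_0$ is preserved by automorphisms fixing $x_0$, so $\psi_t(x,w) \vdash s(x)$. By Lemma \ref{strong type}, every $x_t$ lies in $\pcl(w)$. This contradicts Lemma \ref{continuum}.
\end{proof}

\section{Dense orders}\label{sec dense}

Since Section \ref{sec relative} does not use minimality, it gives information about every Ehrenfeucht theory. In Ehrenfeucht's example, the model in which the constants have a least upper bound is both universal and prime over one element, and the strict order property comes from a dense order. Neither feature is special to that example.

\begin{corollary}\label{ehr}
Let $T$ be an Ehrenfeucht theory.
\begin{enumerate}
\item[(1)] For every finite $A$, the theory $T_A$ has a model that is prime over a finite tuple and elementarily embeds all countable models of $T_A$.
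\item[(2)] If $T$ has the strict order property, then $T^{\eq}$ defines a nonempty dense strict partial order. In particular, $T$ is then not pseudofinite.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (1) follows from Fact \ref{benda} and Theorem \ref{relative}. For (2), apply Proposition \ref{gap} to the codes of the instances of a formula with the strict order property. A nonempty dense strict partial order cannot be interpreted in a finite structure.
\end{proof}

The long-standing conjecture that every Ehrenfeucht theory has the strict order property (\cite{PT}, Conjecture 1) is therefore equivalent to the apparently stronger statement that every Ehrenfeucht theory interprets a nonempty dense strict partial order. Our arguments do not decide that conjecture.

We used minimality once to find the set $D$, and once more in Lemma \ref{codes}. We do not know whether the second use can be avoided.

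\begin{question}\label{question}
Let $T$ be small with prime model $M$. Suppose that $D(M) \subseteq \acl(A)$ for some finite $A \subseteq M$ and some infinite $A$-definable set $D$. Must $T$ have infinitely many countable models?
\end{question}

\end{document}
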